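\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\bs}{\beta^{\ast}}
\newcommand{\hb}{\widehat{\beta}}

\title{Computational Hardness of Robust High-Dimensional Mean Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robust regression aims to achieve, with only two moments of the errors, the accuracy and confidence available under Gaussian errors. Can this be done in polynomial time under the same condition on the covariates that makes it statistically possible? We show that it cannot, unless $\mathrm{NP}=\mathrm{RP}$. Under a small-ball condition alone, the rate $\sqrt{\{p+\log(1/\delta)\}/n}$ and its sparse analogue are attainable with probability $1-\delta$. For a known smooth symmetric error density, this rate is attainable in polynomial time if and only if the errors have an exponential moment, and in that case Huber's estimator attains it. The hardness holds for independent observations without contamination, with bounded covariates, a condition number that does not grow with $p$, and sparse coefficients. We further locate the computational threshold. For Student errors, a sample size of order $p+\log(1/\delta)$ suffices statistically, but polynomial-time estimators need $p^{1-o(1)}\log(1/\delta)$ observations, and order $p\log(1/\delta)$ is enough. Below this threshold their error is exponentially large.
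\end{abstract}

\section{Introduction}

Large data sets often combine many covariates with responses that are far from Gaussian. Least squares then remains accurate on average, but its error has a heavy tail, and it gives poor guarantees at the high confidence levels needed for simultaneous statements. Following Catoni's work on the mean \cite{Cat}, Fan, Li and Wang \cite{FLW} asked how to estimate a high-dimensional mean regression function efficiently when the errors have only a second moment. They showed that a penalized Huber loss \cite{Hub} with a diverging threshold recovers the light-tailed rate for sub-Gaussian covariates. Sun, Zhou and Fan \cite{SZF} developed this approach further.

Later work weakened the conditions on the covariates along two lines. Tournaments and related procedures \cite{LM20,Dep} attain the sub-Gaussian rate $\sqrt{\{p+\log(1/\delta)\}/n}$ under conditions of small-ball type, but no efficient algorithm is known for computing them. Polynomial-time procedures either use about $p\log(1/\delta)$ observations, as does the median of least squares estimators \cite{HS,Min}, or assume bounded kurtosis or more \cite{CHKRT,PJL}. The recent account \cite{TLSJ} describes this division between statistical optimality under weak conditions and efficiency under stronger ones.

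The available computational lower bounds do not explain the division. Those in \cite{CHKRT,DKS,ABCS} concern restricted classes of algorithms, and the last two require adversarial contamination. The bounds of \cite{HM,HL} also require contamination and rest on the small-set expansion hypothesis. The bound of \cite{ZWJ} comes from searching for a sparse vector under a poorly conditioned design, and holds already for Gaussian errors.

Is the division real, and if so, which error distributions cause it? We answer both questions under the assumption $\mathrm{NP}\ne\mathrm{RP}$, that satisfiability has no randomized polynomial-time algorithm. The optimal rate is statistically attainable with no upper bound of any kind on the covariates. Among smooth symmetric error laws, it is attainable in polynomial time exactly for those with an exponential moment. The boundary of tractability is thus the classical definition of a heavy tail. For Student errors we also show that the sample size $p\log(1/\delta)$ of the median-of-means method cannot be improved by any power of $p$. We know of no earlier NP-hardness result for regression with i.i.d.\ heavy-tailed errors.

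The reason that worst-case complexity applies to i.i.d.\ data is simple. An estimator that fails with probability $e^{-t}$ must also succeed on any data distribution within Kullback--Leibler divergence $t/20$ of the model. Under heavy tails this budget pays for many large residuals, and their locations can encode the solution of a hard problem.

The paper is organized as follows. Section 2 gives the statistical benchmark. Section 3 establishes the dichotomy between light and heavy tails. Section 4 determines the sample size needed in polynomial time. The proofs are collected in Section 5.

\section{RA-depth estimator}

We observe $n$ independent copies of $(x,y)\in\R^p\times\R$ with
\begin{equation}\label{model}
y=x^T\bs+\epsilon .
\end{equation}
The failure probability is written as $\delta=e^{-t}$ with $t\ge1$. The letter $C$ denotes absolute constants, and subscripts indicate what other constants depend on. We use two conditions.
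\begin{itemize}
\item[(C1)] $\E(\epsilon\mid x)=0$ and $\E\epsilon^2\le\sigma^2$.
\item[(C2)] $P(|x^Tv|\ge\kappa\|v\|_2)\ge\theta$ for all $v\in\R^p$, where $\kappa,\theta>0$.
\end{itemize}
Condition (C1) allows asymmetric and heteroscedastic errors. Condition (C2) is the small-ball condition \cite{KM,LM17}, normalized by the Euclidean norm as in \cite{LM17}. It says that the covariates carry information in every direction, and it places no upper bound on them.

Let $\bs$ have at most $s$ nonzero entries and put $d=s\log(ep/s)$, so that $d=p$ when $s=p$. Let $\psi_\tau(u)=\max\{-\tau,\min(u,\tau)\}$ with $\tau=\sigma\sqrt{n/(d+t)}$, and define
\[
S(\beta)=\sup_{\|v\|_0\le2s}\Big|\frac1n\sum_{i=1}^n\psi_\tau(y_i-x_i^T\beta)\,\sgn(x_i^Tv)\Big| .
\]
Let $\hb$ minimize $S$ over $s$-sparse vectors to within $\sigma/\sqrt n$. This combines regression depth \cite{RH} with the robust approximate quadratic (RA) score of \cite{FLW}, so we call it the RA-depth estimator.

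\begin{thm}\label{stat}
Assume (C1), and (C2) for $2s$-sparse $v$. If $n\ge C(d+t)/\theta^2$, then with probability at least $1-e^{-t}$,
\[
\|\hb-\bs\|_2\le\frac{C\sigma}{\kappa\theta}\sqrt{\frac{d+t}{n}} .
\]
\end{thm}

This is the minimax order already for Gaussian covariates and errors; see \cite{RWY} for the term $d$, while the term $t$ follows from a two-point comparison. The proof is a VC argument in the spirit of \cite{KM,Dep}. What matters below is that neither the error nor the required sample size depends on how large the covariates can be.

\section{Computational dichotomy between light and heavy tails}

In computational statements the covariates take rational values. A \emph{polynomial-time estimator} is a randomized algorithm that receives $t$, the covariates, and the responses rounded to polynomially many binary places. Its running time is polynomial in $t$ and the length of this input.

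Light tails cause no difficulty. Let $\ell_\tau(u)=\int_0^u\psi_\tau$ be the Huber loss.

\begin{thm}\label{huber}
Assume (C2). Suppose that, given $x$, the error is symmetric and $\E(e^{|\epsilon|/\sigma}\mid x)\le2$. If $n\ge C(p+t)/\theta^2$, then with probability at least $1-e^{-t}$, every minimizer $\hb$ of $\sum_i\ell_{4\sigma}(y_i-x_i^T\beta)$ satisfies
\[
\|\hb-\bs\|_2\le\frac{C\sigma}{\kappa\sqrt\theta}\sqrt{\frac{p+t}{n}} .
\]
\end{thm}

For the lower bounds we make the problem as easy as possible, by fixing an error law $F$ that is known to the estimator.
\begin{itemize}
\item[(C3)] The error is independent of $x$. Its law $F$ has finite variance and a symmetric density $e^{-\rho}$ with $|\rho''|\le K$. For rational $m$, the rounding of $m+\epsilon$ to $L$ binary places can be simulated within total variation $\nu$ in time polynomial in $L$, $1/\nu$ and the length of $m$.
\end{itemize}
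Examples are the normal and logistic laws, Student laws with more than two degrees of freedom, and densities proportional to $\exp\{-(1+u^2)^{\alpha/2}\}$ with rational $0<\alpha\le2$. We call $F$ \emph{heavy-tailed} if $\E e^{c|\epsilon|}=\infty$ for all $c>0$. We say that $F$ has \emph{polynomial tails} if $\rho(u)\le C_F\log(2+|u|)$. The divergence between $F$ and its shift by $u$ is the even function
\[
D(u)=\E\{\rho(\epsilon+u)-\rho(\epsilon)\}.
\]

Our designs are assembled from the following objects.

\begin{dfn}
A \emph{test} of dimension $N$ is a random rational vector $a=(a_0,a')\in\R\times\R^N$. It is \emph{sound} if
\[
P(|a^Tv|\ge2|v_0|)\ge10^{-5}\quad\text{for all }v=(v_0,v').
\]
It is \emph{$(R,\eta,B)$-complete} if some $v=(1,v')$ with $\|v'\|_2\le B$ satisfies $\E D(2R\,a^Tv)\le\eta$.
\end{dfn}

Take tests $a^{(0)},a^{(1)}$ of dimensions $N_0,N_1$, an integer $p>N_0+N_1$, and an integer $M\ge RB\sqrt{18K/\eta}$. Write
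\[
\beta=(b,\beta^{(0)},\beta^{(1)},\beta^{(2)})\in\R\times\R^{N_0}\times\R^{N_1}\times\R^{p-1-N_0-N_1},
\]
and put $s_0=-1$ and $s_1=1$. Generate a pair $(x,m)$ by choosing $j\in\{0,1,2\}$ uniformly.
\begin{itemize}
\item If $j\in\{0,1\}$, draw $a$ from test $j$. Define $x$ by $x^T\beta=a_0b+Ma'^T\beta^{(j)}$, and set $m=-s_jRa_0$.
\item If $j=2$, let $x$ have first coordinate zero and independent uniform $\pm3$ entries elsewhere, and set $m=0$.
\end{itemize}
Finally multiply $(x,m)$ by an independent random sign. Put $\theta_0=10^{-6}$.

\begin{lem}\label{transfer}
Assume (C3). Suppose that test $j$ is $(R,\eta,B)$-complete and test $1-j$ is sound. Then $x$ satisfies (C2) with $(\kappa,\theta)=(1,\theta_0)$, and there is a $\bs$ with $\|\bs\|_0\le1+N_j$ that has the following property. Let $t\ge10(n\eta+1)$, and let $\hb$ satisfy $P(\|\hb-\bs\|_2\ge R)\le e^{-t}$ in model \eqref{model} with this design. When $\hb$ is applied to $n$ independent copies of $(x,m+\epsilon)$, its first coordinate has sign $s_j$ with probability at least $0.9$.
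\end{lem}

The data $(x,m+\epsilon)$ can be simulated without knowing which test is complete. It therefore remains to encode satisfiability in a test. We use the 2-to-1 games theorem \cite{KMS17,DKKMS,KMS23}. A 2-to-1 game is a bipartite multigraph with a label set for each side. Each edge $e=(u,u')$ carries a map $\pi_e$ from left labels to right labels, with fibers of size two. The value of the game is the largest fraction of edges satisfying $\pi_e(l_u)=l_{u'}$ under a labeling $(l_u)$. The theorem states that, for every $\zeta>0$, there is a polynomial-time reduction from 3-SAT to such games with label sets of bounded size. Satisfiable formulas give value at least $1-\zeta$, and unsatisfiable ones give value at most $\zeta$.

\begin{lem}\label{game}
Let $F$ satisfy (C3) and be heavy-tailed. Fix an integer $R\ge1$ and $\eta\in(0,1)$. There is a rational $g\ge2$ such that, for each fixed integer $L\ge1$, a 3-CNF formula can be converted in polynomial time into a sampler for a test with these properties. The test is $(R,\eta,\sqrt2)$-complete if the formula is satisfiable, and sound otherwise. In both cases,
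\[
|a_0|\le2\cdot10^4,\qquad\|a'\|_\infty\le Cg/L,\qquad\E(a^Tv)^2\le C(v_0^2+g\|v'\|_2^2).
\]
If $F$ has polynomial tails, one can take $g\le C_F\eta^{-1}\log(2R/\eta)$.
\end{lem}

Let $\mathcal D(\kappa_u)$ be the class of designs that satisfy (C2) with $(\kappa,\theta)=(1,\theta_0)$ and
\[
\E x=0,\qquad\|x\|_\infty\le2\cdot10^4,\qquad\lambda_{\max}(\E xx^T)\le\kappa_u .
\]
By (C2), these designs also have $\lambda_{\min}(\E xx^T)\ge\theta_0$. We call a sequence of positive integers indexed by $p$ \emph{admissible} if it is bounded by a polynomial in $p$ and computable in time polynomial in $p$.

\begin{thm}\label{hard}
Let $F$ satisfy (C3) and be heavy-tailed. For every integer $R\ge1$ and rational $\eta\in(0,1)$ there is a constant $\kappa_u$ such that the following holds. Let $c>0$ and let $n=n(p)\to\infty$ be admissible. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time estimator satisfies
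\[
P(\|\hb-\bs\|_2\ge R)\le e^{-\eta n}
\]
for all large $p$, all designs in $\mathcal D(\kappa_u)$ and all $\bs$ with $\|\bs\|_0\le p^c$. If $F$ has polynomial tails, one can take $\kappa_u=C_FR^2\eta^{-2}\log(2R/\eta)$.
\end{thm}

Call an estimator \emph{rate-optimal for $F$} if there is a constant $C_F$ with the following property. Whenever $n\ge C_F(p+t)$, its error is at most $C_F\sqrt{(p+t)/n}$ with probability at least $1-e^{-t}$, for every $\bs\in\R^p$ and every design satisfying (C2) with $(\kappa,\theta)=(1,\theta_0)$. The three theorems above give our main result.

\begin{thm}\label{main}
Let $F$ satisfy (C3). A rate-optimal estimator for $F$ always exists. Assuming $\mathrm{NP}\ne\mathrm{RP}$, a rate-optimal polynomial-time estimator exists if and only if $\E e^{c|\epsilon|}<\infty$ for some $c>0$. In that case Huber's estimator is one.
\end{thm}

We now compare these results with the existing theory.
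\begin{enumerate}
\item Theorem \ref{hard} covers the sparse regime $s\log p\ll n\ll p$. There the RA-depth estimator has error $O(\sqrt\eta)$ for small $\eta$, uniformly in $\kappa_u$. No polynomial-time estimator can guarantee even a bounded error uniformly in $\kappa_u$. For Student errors and fixed $\eta$, it loses a factor of order at least $\sqrt{\kappa_u/\log\kappa_u}$.

\item The covariates in Theorem \ref{hard} are bounded, their covariance has eigenvalues between two constants, and their law may be disclosed to the estimator. With Gaussian errors and $n\ge C(p+t)$, least squares is optimal on the same designs. The hardness is caused by the tail of the errors.

\item There is no conflict with \cite{FLW,SZF,CHKRT,PJL}. Their guarantees depend on a sub-Gaussian parameter or on the kurtosis of $x$. If the small-ball condition is normalized by $\{\E(x^Tv)^2\}^{1/2}$, our designs satisfy it with constant $\kappa_u^{-1/2}$. Theorem \ref{hard} shows that a polynomial-time guarantee must deteriorate with this constant, although the statistical guarantee does not. It makes no claim about a fixed $\kappa_u$ as $\eta\to0$.
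\end{enumerate}

\section{Connection with median-of-means}

Theorem \ref{hard} concerns $t$ proportional to $n$. We next ask how large $t$ may be before computation becomes an obstacle. The upper bounds are variations on the method of \cite{HS,Min}.

\begin{thm}\label{blocks}
Assume (C1) and (C2).
\begin{itemize}
\item[(a)] If $\E(\epsilon^2\mid x)\le\sigma^2$ and $n\ge C_\theta\,pt$, a polynomial-time estimator has error at most $C_\theta(\sigma/\kappa)\sqrt{(p+t)/n}$ with probability at least $1-e^{-t}$.
\item[(b)] If $n\ge C_\theta(p+t)$, a polynomial-time estimator has error at most $C_\theta(\sigma/\kappa)\sqrt p\,\exp(C_\theta\,pt/n)$ with probability at least $1-e^{-t}$.
\end{itemize}
\end{thm}

Both parts are essentially sharp. To show this we use a recent theorem of Hair and Sahai \cite[Theorem 1.6]{HaS}, which is a preprint and is needed only in this section. Over the reals it reads as follows. For every $\varepsilon\in(0,1)$, a polynomial-time reduction maps a 3-CNF formula to an integer matrix $A$ with $N$ columns and an integer $w\ge1$. If the formula is satisfiable, $\ker A$ contains a nonzero vector with at most $w$ nonzero entries. Otherwise every nonzero vector in $\ker A$ has more than $N^{1-\varepsilon}w$ nonzero entries.

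That theorem counts nonzero entries however small they are, whereas a residual is charged according to its size. The next lemma supplies the quantitative form that we need.

\begin{lem}\label{code}
Let $F$ satisfy (C3) and have polynomial tails, and fix $\varepsilon\in(0,1/2)$. Given a 3-CNF formula and any $p$ exceeding a fixed polynomial in its size, one can construct, in time polynomial in $p$, a sampler for a test of dimension at most $p/3$. The test is sound if the formula is unsatisfiable. Otherwise it is $(R,\,C_Fp^{-1+3\varepsilon}\log R,\,2^p)$-complete for every $R\ge2$.
\end{lem}

\begin{thm}\label{threshold}
Let $F$ satisfy (C3) and have polynomial tails. Fix a rational $\gamma\in(0,1)$, and let $n(p)$ and $t(p)\ge20$ be admissible with $n\le p^{1-\gamma}t$. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time estimator satisfies
\[
P\big\{\|\hb-\bs\|_2\ge\exp(p^{1-\gamma}t/n)\big\}\le e^{-t}
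\]
for all large $p$, all $\bs\in\R^p$ and all designs satisfying (C2) with $(\kappa,\theta)=(1,\theta_0)$.
\end{thm}

The optimal rate is therefore attainable from $n\asymp p+t$ observations, but in polynomial time only from $n=p^{1-o(1)}t$. For example, let $t=p$ and $n=\lfloor p^{2-2\gamma}\rfloor$ with $\gamma<1/2$. The minimax error tends to zero like $p^{\gamma-1/2}$, yet no polynomial-time estimator can guarantee an error below $\exp(p^\gamma)$. By Theorem \ref{blocks}(b), the exponent in Theorem \ref{threshold} is correct up to an arbitrarily small power of $p$. Unlike Theorem \ref{hard}, this result uses designs whose condition number grows with $p$. We do not determine the corresponding threshold for sparse regression.

\section{Proofs}

Write $P_n$ for the empirical measure. Let $\mathcal A$ be a class of sets with VC dimension at most $V$, and let $|f|\le\tau$ and $\E f^2\le\sigma^2$. The maximal inequality \cite[Theorems 2.6.7 and 2.14.1]{VW} and Bousquet's inequality \cite{Bou} give, with probability at least $1-e^{-t}/4$,
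\begin{equation}\label{vc}
\sup_{A\in\mathcal A}|(P_n-P)f1_A|\le C\{\sigma\sqrt{(V+t)/n}+\tau t/n\}.
\end{equation}
In particular, under (C2) and for $n\ge C(p+t)/\theta^2$, with the same probability,
\begin{equation}\label{sb}
P_n(|x^Tv|\ge\kappa\|v\|_2)\ge\theta/2\quad\text{for all }v.
\end{equation}
For independent random signs $\omega_i$, the Paley--Zygmund inequality gives
\begin{equation}\label{pz}
P\Big(\Big|\sum_i\omega_iz_i\Big|\ge\|z\|_2/2\Big)\ge3/16 .
\end{equation}
Under (C3), expanding $\rho(\epsilon+u)$ around $\epsilon$ and around $u$, and using $\E\rho'(\epsilon)=\E\epsilon=0$, gives
\begin{equation}\label{D}
0\le D(u)\le Ku^2/2,\qquad D(u)\le\rho(u)+C_F .
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{stat}}]
Half-spaces and complements of slabs with $2s$-sparse normals have VC dimension at most $Cd$, by Sauer's lemma and a union over supports. Since $\E(\epsilon\mid x)=0$,
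\[
|\E\psi_\tau(\epsilon)\sgn(x^Tv)|\le\E|\epsilon|I(|\epsilon|>\tau)\le\sigma^2/\tau .
\]
Thus \eqref{vc} gives $S(\bs)\le z:=C\sigma\sqrt{(d+t)/n}$. Also $P(|\epsilon|>\tau/2)\le4(d+t)/n\le\theta/4$. A second use of \eqref{vc} shows that, for every $2s$-sparse $v$, at least $\theta n/2$ indices satisfy both $|x_i^Tv|\ge\kappa\|v\|_2$ and $|\epsilon_i|\le\tau/2$.

Let $\Delta=\bs-\hb$ and $u_i=x_i^T\Delta$. Taking $v=\Delta$ in the definition of $S$,
\[
\frac1n\sum_i\{\psi_\tau(\epsilon_i+u_i)-\psi_\tau(\epsilon_i)\}\sgn(u_i)\le S(\hb)+S(\bs)\le3z .
\]
Every summand is nonnegative, and it is at least $\min(|u_i|,\tau/2)$ when $|\epsilon_i|\le\tau/2$. Hence $\min(\kappa\|\Delta\|_2,\tau/2)\le6z/\theta$. Since $z=C\tau(d+t)/n$, the condition on $n$ gives $6z/\theta<\tau/2$, and the result follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{huber}}]
Take $\sigma=1$, write $\ell=\ell_4$, and condition on covariates satisfying \eqref{sb}. Put $f_i(u)=\ell(\epsilon_i-u)-\ell(\epsilon_i)$ and $\lambda=1/224$. We first show that
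\begin{equation}\label{mgf}
\E e^{f_i(u)}\le e^{17\ell(u)},\qquad\E e^{-\lambda f_i(u)}\le e^{-\lambda\ell(u)/14}.
\end{equation}
The function $\E f_i(u)$ is even, convex and at most $u^2/2$. For $|u|\le2$ its second derivative is at least $P(|\epsilon_i|\le2)>1/2$. Hence $\E f_i(u)\ge u^2/14$ for $|u|\le7$.

Since $|f_i(u)|\le4|u|$, Hoeffding's lemma gives the first bound for $|u|\le4$ and the second for $|u|\le7$. For $|u|>4$, the first follows from $4|u|\le2\ell(u)$. For $|u|>7$, the inequality $f_i(u)\ge4|u|-8|\epsilon_i|-8$ gives
\[
\E e^{-\lambda f_i(u)}\le\exp\{-\lambda(4|u|-8-8\log2)\}\le e^{-2\lambda|u|}.
\]
This proves \eqref{mgf}.

Let $\mathcal L(\Delta)=\sum_if_i(x_i^T\Delta)$, $G(\Delta)=\sum_i\ell(x_i^T\Delta)$ and $\mathcal K=\{G\le T\}$, where $T=C(p+t)$. By \eqref{sb}, $\mathcal K$ is a symmetric convex body. Note that $G(2\Delta)\le4G(\Delta)$. By \eqref{mgf}, for a fixed $\Delta$,
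\[
P\{\mathcal L(\Delta)>69T\}\le e^{-T}\ \text{ if }G(\Delta)\le4T,\qquad
P\{\mathcal L(\Delta)<T/112\}\le e^{-\lambda T/112}\ \text{ if }G(\Delta)\ge T/4 .
\]
In the norm with unit ball $\mathcal K$, take a $1/2$-net $\mathcal N_1$ of $\mathcal K$ and an $r$-net $\mathcal N_2$ of $\partial\mathcal K$, with $r=10^{-4}$. Both have at most $C^p$ points. With probability at least $1-e^{-t}/2$, we have $\mathcal L\le69T$ on $2\mathcal N_1$ and $\mathcal L\ge T/112$ on $\mathcal N_2/(1+r)$. Since $\mathcal K$ lies in the convex hull of $2\mathcal N_1$, convexity gives $\mathcal L\le69T$ on $\mathcal K$.

For $\Delta\in\partial\mathcal K$, choose $z\in\mathcal K$ with $\Delta+rz\in\mathcal N_2$. By convexity again,
\[
\mathcal L(\Delta)\ge(1+r)\mathcal L\Big(\frac{\Delta+rz}{1+r}\Big)-r\mathcal L(z)\ge T/112-69rT\ge T/500 .
\]
As $\mathcal L(0)=0$, every minimizer lies in $\mathcal K$. Then \eqref{sb} yields $\ell(\kappa\|\hb-\bs\|_2)\le2T/(\theta n)$, which proves the bound. The margin $T/500$ also absorbs rounding of the responses and approximate minimization, so the estimator can be computed in polynomial time by convex programming.
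\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{transfer}}]
Let $\|\beta\|_2=1$. If $|b|\ge1/2$, the sound test gives $P(|x^T\beta|\ge1)\ge10^{-5}/3$. If $|b|<1/2$, the other coordinates have norm at least $\sqrt3/2$, and rows of type 2 give $P(|x^T\beta|\ge1)\ge1/16$ by \eqref{pz}. This proves (C2).

Let $v=(1,v')$ witness the completeness of test $j$. Define $\bs$ by $b=s_jR$ and $\beta^{(j)}=2s_jRv'/M$, with all other entries zero. Up to sign, $x^T\bs-m$ equals $2R\,a^Tv$ on rows of type $j$ and vanishes on rows of type $1-j$. On rows of type 2 its second moment is at most $36R^2B^2/M^2\le2\eta/K$. By \eqref{D}, $\E D(x^T\bs-m)\le\eta$.

Let $Q$ be the law of the $n$ simulated observations and $P$ their law in model \eqref{model}. Then $\mathrm{KL}(Q\|P)\le n\eta$. For $\mathcal E=\{\|\hb-\bs\|_2\ge R\}$, the data processing inequality gives
\[
Q(\mathcal E)\log\{1/P(\mathcal E)\}\le n\eta+\log2 ,
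\]
so $Q(\mathcal E)\le0.1$. Outside $\mathcal E$, the first coordinate of $\hb$ has sign $s_j$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{game}}]
Encoding labels by signed vectors that are consistent under projection goes back to \cite{ABSS}; see \cite{GRSW} for versions with norms. Here we need a test whose typical size is bounded below on unsatisfiable instances, while on satisfiable ones it has bounded mean absolute value and is rarely nonzero.

\emph{Construction.} Put $c_0=10^{-4}$. Since $F$ is heavy-tailed, $\liminf_{u\to\infty}\rho(u)/u\le0$. By \eqref{D} and the continuity of $\rho$, there is a rational $g\ge2$ with
\begin{equation}\label{g}
D(4Rg/c_0)\le\eta g .
\end{equation}
For polynomial tails, an integer of order $\eta^{-1}\log(2R/\eta)$ suffices. Choose $\zeta<1/(2g^2)$ so small that $\zeta K(8R\lceil\sqrt g\rceil/c_0)^2\le2\eta$. Apply the 2-to-1 games theorem with this $\zeta$, and let $J$ be the number of edges. Isolated vertices are discarded.

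For each vertex $u$ and label $l$, let $v'$ have $L^2J\deg(u)$ coordinates $v_{u,l,i}$, and set
\[
T_u(l)=\frac1{L\deg(u)}\sum_iv_{u,l,i}.
\]
For a uniformly random edge $e=(u,u')$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{norm}
\E(\|T_u\|_2^2+\|T_{u'}\|_2^2)\le\|v'\|_2^2 .
\end{equation}
Let $\xi_l$ be independent, equal to $g$ with probability $1/g$ and to zero otherwise. Let $\omega_l$ be independent random signs, and write $(\pi_eT_u)(l')=\sum_{l:\pi_e(l)=l'}T_u(l)$. Define
\[
\Phi_u=v_0+\sum_l(\xi_l-1)T_u(l),\qquad
\Phi_e=\lceil\sqrt g\rceil\sum_{l'}\omega_{l'}(\pi_eT_u-T_{u'})(l').
\]
The test draws $e=(u,u')$, chooses $\Phi$ uniformly from $\Phi_u,\Phi_{u'},\Phi_e$, and sets $a^Tv=2\Phi/c_0$. The bounds on $a_0$ and $a'$ are immediate. The second moment bound follows from \eqref{norm}, $\mathrm{var}(\xi_l)\le g$ and $\|\pi_eT_u\|_2^2\le2\|T_u\|_2^2$.

\emph{Completeness.} Take a labeling $(l_u)$ of value at least $1-\zeta$. Set $v_0=1$ and $v_{u,l,i}=I(l=l_u)/(LJ)$. Then $T_u$ is the indicator of $l_u$, and $\|v'\|_2^2=2$. We have $\Phi_u=\xi_{l_u}$, so each vertex test has $\E D(2R\,a^Tv)\le\eta$ by \eqref{g}. The edge test vanishes on satisfied edges and is always at most $2\lceil\sqrt g\rceil$ in absolute value. It obeys the same bound by \eqref{D} and the choice of $\zeta$.

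\emph{Soundness.} By homogeneity we may take $v_0=1$. Put $H_u=\{l:|T_u(l)|>1/g\}$. We claim that, for a fixed vertex $u$, the bound $P(|\Phi_u|\ge c_0)\le c_0$ implies
\begin{equation}\label{list}
|H_u|\le\frac g{200},\qquad\sum_{l\notin H_u}T_u(l)^2\le\frac1{200g},\qquad\sum_{l\in H_u}T_u(l)^2\ge\frac{50}g .
\end{equation}
Indeed, for $0\le z\le1$ we have $\E\cos(z\Phi_u)\ge1-3c_0$. By independence,
\begin{align*}
(1-3c_0)^2\le|\E e^{\mathrm iz\Phi_u}|^2
&=\prod_l\Big[1-\frac2g\Big(1-\frac1g\Big)\{1-\cos(zgT_u(l))\}\Big]\\
&\le\exp\Big[-\frac1g\sum_l\{1-\cos(zgT_u(l))\}\Big].
\end{align*}
Take logarithms, integrate over $z\in[0,1]$, and use $1-(\sin r)/r\ge\min(r^2,1)/7$. This gives
\[
\sum_l\min\{g^2T_u(l)^2,1\}\le49c_0g\le g/200 ,
\]
which proves the first two bounds in \eqref{list}.

With probability at least $1-1/200$, all $\xi_l$ with $l\in H_u$ vanish. The sum $\sum_{l\notin H_u}(\xi_l-1)T_u(l)$ has mean zero and variance at most $1/200$, so its absolute value is at most $1/4$ with probability at least $0.92$. These two events and $\{|\Phi_u|<c_0\}$ have a common outcome. At that outcome we find $|1-\sum_{l\in H_u}T_u(l)|\le1/4+c_0$. Thus $\sum_{l\in H_u}T_u(l)\ge1/2$, and the third bound follows from the Cauchy--Schwarz inequality.

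Now suppose that $P(|a^Tv|\ge2)=P(|\Phi|\ge c_0)<c_0/6$. By Markov's inequality, for at least half of the edges each of the three variables $\Phi_u,\Phi_{u'},\Phi_e$ reaches $c_0$ in absolute value with probability at most $c_0$. Fix such an edge, so that \eqref{list} holds at both ends.

If $\pi_e(H_u)$ and $H_{u'}$ were disjoint, the restriction of $\pi_eT_u$ to $H_{u'}$ would involve only labels outside $H_u$. Since fibers have size two, its squared norm would be at most $1/(100g)$. Then
\[
\|\pi_eT_u-T_{u'}\|_2\ge(\sqrt{50}-0.1)/\sqrt g\ge6/\sqrt g ,
\]
and \eqref{pz} would give $P(|\Phi_e|\ge3)\ge3/16$, a contradiction. So the two sets intersect.

Label each vertex independently by a uniform element of $H_u$, or arbitrarily if $H_u$ is empty. Each of these edges is satisfied with probability at least $1/g^2$. The game therefore has value at least $1/(2g^2)>\zeta$, and the formula is satisfiable. Since $c_0/6>10^{-5}$, unsatisfiable formulas give sound tests.
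\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{hard}}]
Apply Lemma \ref{game} with $\eta'=\eta/20$. Let $M=\lceil R\sqrt{36K/\eta'}\rceil$, and choose $L$ so large that $M\|a'\|_\infty\le1$. For any two formulas, the design built from their tests has mean zero, $\|x\|_\infty\le2\cdot10^4$ and
\[
\lambda_{\max}(\E xx^T)\le\kappa_u:=C(1+gM^2).
\]
The bound on $g$ gives the stated $\kappa_u$ for polynomial tails. Take $p$ to be a sufficiently large polynomial in the size of the formulas, so that $1+N_0+N_1\le\min(p,p^c)$ and $\eta n\ge10(n\eta'+1)$.

Suppose that the estimator exists. If exactly one of the two formulas is satisfiable, Lemma \ref{transfer} shows that the design belongs to $\mathcal D(\kappa_u)$, and that the estimator identifies this formula with probability at least $0.9$. By (C3), its input can be simulated in polynomial time within total variation $0.1$. Majority voting over independent runs makes the probability of a wrong answer exponentially small.

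We finish by Selman's self-reduction \cite{Sel}. Given a satisfiable formula, set its first variable to $0$ and to $1$, and apply the procedure to the two resulting formulas, with a polynomial time limit. If only one is satisfiable, it is selected with high probability. If both are, either choice will do. Repeating this for each variable produces a satisfying assignment with probability at least $1/2$, and the assignment can be verified. Hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Existence follows from Theorem \ref{stat} with $s=p$. If $F$ has an exponential moment, Theorem \ref{huber} applies for a large enough $\sigma$. Otherwise, suppose that a polynomial-time estimator is rate-optimal with an integer constant $C_F$. For $t=p$ and $n=2C_Fp$, its error is at most $\sqrt{C_F}$ with probability at least $1-e^{-n/(2C_F)}$. Theorem \ref{hard} with $R=C_F+1$, $\eta=1/(2C_F)$ and $c=1$ then gives $\mathrm{NP}=\mathrm{RP}$.
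\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{blocks}}]
Let $m=\lceil Cp/\theta^2\rceil$. Rounding the responses changes the least squares estimators below by an exponentially small amount, which we ignore.

(a) Split the sample into $k=\lfloor n/m\rfloor$ blocks of size $m$. Call a block good if its Gram matrix has smallest eigenvalue at least $\theta\kappa^2m/2$. By \eqref{sb}, this has probability at least $3/4$. Thus at least $k/2$ blocks are good, except with probability $e^{-k/8}\le e^{-t}/2$.

Goodness depends only on the covariates. Given which blocks are good, their least squares estimators are therefore i.i.d.\ with mean $\bs$ and covariance $\Sigma\preceq2\sigma^2(\theta\kappa^2m)^{-1}I$. From $k'\ge Ct$ i.i.d.\ vectors with covariance $\Sigma$, the polynomial-time estimator of Hopkins \cite{Hop} estimates the mean with error at most $C\sqrt{(\mathrm{tr}\,\Sigma+\|\Sigma\|t)/k'}$, with probability at least $1-e^{-t}/2$. Applying it to the good blocks proves (a).

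(b) Let $k=\lceil n/(20m)\rceil$ and $U^2=20em\exp\{20m(t+2)/n\}$. The probability that at least $k$ errors exceed $\sigma U$ in absolute value is at most $\{en/(kU^2)\}^k\le e^{-t-2}$. Condition on a sample for which this does not happen and \eqref{sb} holds.

Draw $m$ indices with replacement. With probability at least $0.95$, none has a large error. The empirical design satisfies (C2) with $\theta/2$, so with probability at least $0.8$ the resampled Gram matrix has smallest eigenvalue at least $\theta\kappa^2m/4$. On both events, least squares has error at most $r=2\sigma U/(\kappa\sqrt\theta)$.

Repeat this $\lceil Ct\rceil$ times. Except with probability $e^{-t}/4$, more than half of the estimates lie within $r$ of $\bs$. Output the estimate that is the center of the smallest ball containing more than half of them. Its error is at most $3r$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{code}}]
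Let $(A,w)$ be given by the theorem of Hair and Sahai. We may assume that $N\ge2$ and that $A$ has at least one row. Put
\[
h=\sum_{i,j}\{1+\lceil\log_2(1+|A_{ij}|)\rceil\},\qquad W=\lfloor N^{1-\varepsilon}w\rfloor+1,\qquad\Lambda_0=2^{6h}.
\]
Then $N\le h$, and every minor of $A$ is at most $2^h$ in absolute value. Take $p$ so large that $3N\le p^\varepsilon$ and $h^2\log_2p\le p^\varepsilon$. Let $k$ be the largest integer with $N^k\le p/3$. Then $N^k\ge p^{1-\varepsilon}$ and $kh^2\le p^\varepsilon$.

\emph{Construction.} Let $v'=V\in(\R^N)^{\otimes k}$, and let $q\in\R^N$ have entries $q_j=2^{(h+1)j}$. The \emph{residuals} of $v=(v_0,V)$ are the number $v_0-\langle q^{\otimes k},V\rangle$ and the entries of $Az$, for all axis-parallel fibers $z$ of $V$. Select each entry of $V$ independently with probability $W^{-k}$. Let $a^Tv$ be $2\Lambda$ times the sum of all residuals and all selected entries, each multiplied by an independent random sign, where $\Lambda=2^{12kh^2}$.

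\emph{Soundness.} Let the formula be unsatisfiable. Then every $z\in\R^N$ satisfies
\begin{equation}\label{robust}
\|Az\|_\infty\ge\|z\|_\infty/\Lambda_0\quad\text{or}\quad\#\{j:|z_j|\ge\|z\|_\infty/\Lambda_0\}\ge W .
\end{equation}
To see this, let $S$ be the set in \eqref{robust} and suppose that $|S|<W$. The columns of $A_S$ are linearly independent, so Cramer's rule gives
\[
\|z\|_\infty=\|z_S\|_\infty\le4^h\|A_Sz_S\|_\infty\le4^h(\|Az\|_\infty+4^h\|z\|_\infty/\Lambda_0).
\]
The first alternative in \eqref{robust} follows.

Let $v_0=1$ and suppose that every residual is smaller than $1/\Lambda$ in absolute value. Since $\|q\|_1\le2^{4h^2}$, we have $\|V\|_\infty\ge2^{-1-4kh^2}$, and hence $\Lambda_0^{-k}\|V\|_\infty\ge1/\Lambda$. Start from a largest entry of $V$ and apply \eqref{robust} along the axes in turn. After $j$ steps there are $W^j$ entries of size at least $\Lambda_0^{-j}\|V\|_\infty$, whose first $j$ indices form distinct tuples. So $W^k$ entries have size at least $1/\Lambda$, and one of them is selected with probability at least $1-1/e$.

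In every case, then, with probability at least $1-1/e$ the signed sum contains a term of size at least $1/\Lambda$. Conditioning on all other signs gives $P(|a^Tv|\ge2)\ge(1-1/e)/2$.

\emph{Completeness.} Let the formula be satisfiable, and take a nonzero $z\in\ker A$ of smallest support. It has at most $w$ nonzero entries. By Cramer's rule it can be scaled to have integer entries of size at most $2^h$. The choice of $q$ then ensures $|q^Tz|\ge1$. Put $v_0=1$ and $V=(z/q^Tz)^{\otimes k}$. All residuals vanish, and $\|V\|_2\le2^{2kh}\le2^p$. Moreover,
\[
P(a^Tv\ne0)\le(w/W)^k\le N^{-(1-\varepsilon)k}\le p^{-1+2\varepsilon},\qquad|a^Tv|\le2^{15kh^2}.
\]
By \eqref{D}, $\E D(2R\,a^Tv)\le C_Fp^{-1+2\varepsilon}(\log R+kh^2)\le C_Fp^{-1+3\varepsilon}\log R$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{threshold}}]
Apply Lemma \ref{code} with $\varepsilon=\gamma/4$. Since $p^{1-\gamma}t/n\ge1$, we can compute a power of two $R$ with $p^{1-\gamma}t/n\le\log R\le3p^{1-\gamma}t/n$. For large $p$,
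\[
C_Fp^{-1+3\varepsilon}\log R\le3C_Fp^{-\gamma/4}\,t/n\le\eta:=t/(20n).
\]
Also $10(n\eta+1)\le t$, because $t\ge20$. The numbers $R$ and $M$ and all entries of the tests have polynomially many bits. By Lemma \ref{transfer}, the estimator identifies the satisfiable one of two formulas whenever exactly one is satisfiable. The self-reduction in the proof of Theorem \ref{hard} gives $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\end{document}
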